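# An affine Duflo theorem for quadratic Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Feigin–Frenkel theorem to every finite-dimensional complex Lie algebra with a non-degenerate invariant symmetric bilinear form. At the critical level, the centre of its affine vertex algebra is isomorphic to the algebra of classical invariants, by a map that preserves symbols. No assumption is made on the invariants or on the singular set of the coadjoint action. The result therefore covers all Drinfeld doubles of Lie bialgebras and all cotangent Lie algebras. We construct the central elements with rational coefficients and then show that they have no poles.

## 1 Introduction

Duflo's theorem [1] identifies the centre of the enveloping algebra of any finite-dimensional complex Lie algebra $\mathfrak g$ with $S(\mathfrak g)^{\mathfrak g}$. Its affine counterpart concerns the vacuum module $V^\kappa(\mathfrak g)\cong U(\mathfrak g_-)$, where $\mathfrak g_-=t^{-1}\mathfrak g[t^{-1}]$, at the critical level
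$$\kappa(x,y)=-\tfrac12\operatorname{tr}(\operatorname{ad}x\operatorname{ad}y).$$
The $\mathfrak g[t]$-invariant vectors form a commutative differential algebra $\mathfrak z(\hat{\mathfrak g})$. Taking symbols gives an inclusion
$$\operatorname{gr}\mathfrak z(\hat{\mathfrak g})\subset S(\mathfrak g_-)^{\mathfrak g[t]}.\tag{1.1}$$
Feigin and Frenkel [2,3] proved that equality holds for simple $\mathfrak g$. Their theorem is the source of the higher Gaudin Hamiltonians [4] and of the quantization of Mishchenko–Fomenko subalgebras [5].

The natural question is for which other Lie algebras (1.1) is an equality. Yakimova [6] points out the lack of a Duflo isomorphism in infinite dimensions, and the related problem of quantizing Mishchenko–Fomenko subalgebras of a general Lie algebra is posed in [7,8]. The closest earlier results treat particular families whose invariants form a polynomial ring. Arakawa and Premet [7] proved equality for a large class of centralizers in simple Lie algebras. Molev [9] constructed central elements for Takiff algebras.

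We consider *quadratic* Lie algebras, that is, those with a non-degenerate invariant symmetric bilinear form. This is the general setting of the Sugawara construction [10,11] and of classical Gaudin models [12]. The class contains the double of every Lie bialgebra, in particular $\mathfrak h\ltimes\mathfrak h^*$ for an arbitrary Lie algebra $\mathfrak h$. Methods that need explicit generators of the invariants are therefore unavailable. We show that (1.1) is an equality for all these algebras, and that its two sides come from isomorphic differential algebras.

Section 2 fixes the notation and treats a small example. Section 3 states the results and describes the structure of $\mathfrak g$. In Section 4 we quantize the commutant of a two-step nilpotent ideal, and in Section 5 we deduce the theorem. Two propositions used along the way are proved in the appendices.

## 2 Vertex algebras and their centres

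### 2.1 Conventions

**Vertex algebras.** We use the $\lambda$-bracket $[a_\lambda b]=\sum_{n\ge0}\lambda^na_{(n)}b/n!$, the product $:\!ab\!:\,=a_{(-1)}b$ and the translation operator $\partial$. All computations rest on two standard identities [13]:
$$[a_\lambda :\!bc\!:]=\,:\![a_\lambda b]c\!:+:\!b[a_\lambda c]\!:+\int_0^\lambda[[a_\lambda b]_\mu c]\,d\mu,\tag{2.1}$$
$$(:\!ab\!:)_{(n)}=\sum_{m\ge0}\big(a_{(-1-m)}b_{(n+m)}+b_{(n-1-m)}a_{(m)}\big).\tag{2.2}$$
The centre $Z$ consists of the vectors killed by all non-negative modes. The non-negative modes of a central vector vanish, and its other modes commute with everything. In particular, a vertex algebra can be localized at central elements.

**Jets.** For a commutative algebra $A$, let $JA$ be the differential algebra freely generated by $A$. If $A$ is a localization of $\mathbb C[x_1,\dots,x_n]$, then $JA=A[\partial^kx_i:k\ge1]$. If $A$ is a Poisson algebra, then $JA$ is a Poisson vertex algebra with $\{a_\lambda b\}=\{a,b\}$ for $a,b\in A$.

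**Lemma 2.1.** *Let $A=K[x_1,\dots,x_r,y_1,\dots,y_p]$ be a Poisson algebra, where $K$ is a field of rational functions. Suppose that $h_1,\dots,h_r\in A$ commute with $K$ and with the $y_j$, and that $(\{h_i,x_j\})\in GL_r(K)$. Then any $f\in JA$ commuting with all $h_i$ lies in $J(K[y])$.*

*Proof.* We have
$$\{h_{i\,\lambda}f\}=\sum_{j,n}\frac{\partial f}{\partial(\partial^nx_j)}\,(\lambda+\partial)^n\{h_i,x_j\}.$$
Suppose that some $\partial^nx_j$ occurs in $f$, and take $n$ maximal. The vanishing of the coefficient of $\lambda^n$ contradicts the invertibility of the matrix. ∎

**The parameter $\hbar$.** Let $V$ be the vertex algebra over $\mathbb C[\hbar]$ freely generated by $\mathfrak g$ with
$$[x_\lambda y]=\hbar[x,y]+\hbar^2\kappa(x,y)\lambda .$$
We write $\{a_\lambda b\}=\hbar^{-1}[a_\lambda b]$. Setting $\hbar=1$ gives $V^\kappa(\mathfrak g)$. Setting $\hbar=0$ gives
$$P=JS(\mathfrak g)=S(\mathfrak g_-),\qquad Z(P)=S(\mathfrak g_-)^{\mathfrak g[t]}.$$
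We grade $V$ by giving degree one to $\hbar$ and to all $\partial^kx$. A homogeneous element of $V$ that reduces to $f\ne0$ modulo $\hbar$ has symbol $f$ at $\hbar=1$.

### 2.2 The Nappi–Witten algebra

The algebra of [10] has brackets $[a,w_1]=w_2$, $[a,w_2]=-w_1$ and $[w_1,w_2]=z$. Here $\kappa(a,a)=1$. After inverting $z$, the commutant of the Heisenberg ideal is generated by $z^{\pm1}$ and $a+(w_1^2+w_2^2)/2z$. The second generator has a pole at $z=0$, and its regular multiple is the Casimir element. Its lift is
$$\hat C=\,:\!za\!:+\tfrac12:\!w_1w_1\!:+\tfrac12:\!w_2w_2\!:.$$
Formula (2.1) gives $\{a_\lambda\hat C\}=\hbar\lambda(\kappa(a,a)-1)z=0$.

The general proof follows the same pattern. We pass to the commutant of a nilpotent ideal, cancel an anomaly using the critical level, and control the poles.

## 3 Overview

### 3.1 Results

**Theorem 3.1.** *Let $\mathfrak g$ be a finite-dimensional complex quadratic Lie algebra. There is an isomorphism of differential algebras*
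$$\psi:S(\mathfrak g_-)^{\mathfrak g[t]}\longrightarrow\mathfrak z(\hat{\mathfrak g})$$
*such that $\psi(f)$ has symbol $f$ for every homogeneous $f$. In particular, (1.1) is an equality.*

**Corollary 3.2.** *For every $\xi\in\mathfrak g^*$, regular or not, there is a commutative subalgebra of $U(\mathfrak g)$ whose associated graded algebra contains all shifts $\partial_\xi^kf$ with $f\in S(\mathfrak g)^{\mathfrak g}$.*

*Proof.* Take the image of $\mathfrak z(\hat{\mathfrak g})\subset U(\mathfrak g_-)$ under $xt^{-m}\mapsto x+\delta_{m,1}\xi(x)$. By [7, Section 2], for any Lie algebra this image is commutative. It contains lifts of the shifts of every homogeneous $f\in S(\mathfrak g)$ that is the symbol of a central vector of conformal weight $\deg f$. For invariant $f$, the component of $\psi(f)$ of that weight is such a vector. ∎

**Simple ideals.** A simple ideal of a quadratic Lie algebra is non-degenerate, so it splits off as an orthogonal direct summand. Both algebras in Theorem 3.1 take direct sums to tensor products.

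For simple $\mathfrak g$ we use the Feigin–Frenkel theorem in the following form [2,3]. Let $p_1,\dots,p_\ell$ be free homogeneous generators of $S(\mathfrak g)^{\mathfrak g}$. They freely generate $S(\mathfrak g_-)^{\mathfrak g[t]}$ as a differential algebra, and $\mathfrak z(\hat{\mathfrak g})$ is freely generated as a differential algebra by vectors with symbols $p_i$. This gives $\psi$ in the simple case. **From now on $\mathfrak g$ has no simple ideals.**

### 3.2 Structure of the algebra

The following description belongs to the theory of double and quadratic extensions [14,15].

**Lemma 3.3.** *Let $\mathfrak i$ be a maximal isotropic ideal and $\mathfrak n=\mathfrak i^\perp$. Then $[\mathfrak i,\mathfrak n]=0$ and $[\mathfrak n,\mathfrak n]\subset\mathfrak i$. Moreover $\mathfrak n/\mathfrak i$ is a completely reducible module of $\mathfrak l=\mathfrak g/\mathfrak n$.*

*Proof.* The first equality follows from invariance of the form. By maximality, $\mathfrak n/\mathfrak i$ has no non-zero isotropic $\mathfrak g$-submodule. Hence all its submodules are non-degenerate, and it is an orthogonal sum of irreducible ones.

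Each summand is a Lie algebra. Its radical, its derived algebra and its simple ideals are stable under derivations, so it is abelian or simple. The preimage of a simple summand would be a central extension of it. The derived algebra of this preimage would be a simple ideal of $\mathfrak g$, which is excluded. ∎

**Coordinates.** Choose vector space complements so that $\mathfrak n=\mathfrak i\oplus\mathfrak a$ and $\mathfrak g=\mathfrak n\oplus\mathfrak l$. Let $\rho:\mathfrak l\to\mathfrak{so}(\mathfrak a)$ be the action on $\mathfrak n/\mathfrak i$. Fix an orthonormal basis $w_i$ of $\mathfrak a$ and a basis $a_j$ of $\mathfrak l$.

The form identifies $\mathfrak i$ with $\mathfrak l^*$, so $O=S(\mathfrak i)$ is the ring of polynomials in a variable $\zeta\in\mathfrak l$. Put $X=\rho(\zeta)$. For $a\in\mathfrak l$, $w,w'\in\mathfrak a$ and $\varphi\in O$, invariance of the form gives
$$\{a,\varphi\}=d\varphi([\zeta,a]),\quad\{w,\varphi\}=0,\quad[w,w']=\langle Xw,w'\rangle,\quad[a,w]\in\rho(a)w+\mathfrak i.\tag{3.1}$$
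Brackets with $\zeta$ and the operators $\operatorname{ad}$ are from now on those of $\mathfrak l$. Inside these expressions and inside $\rho$, an element of $\mathfrak g$ stands for its image in $\mathfrak l$. With this convention the critical level is
$$\kappa(x,y)=-\operatorname{tr}(\operatorname{ad}_x\operatorname{ad}_y)-\tfrac12\operatorname{tr}(\rho(x)\rho(y)).\tag{3.2}$$

## 4 Lifting the commutant

### 4.1 Localization

Throughout, $R$ is either $K=\operatorname{Frac}O$ or the local ring of an irreducible divisor $D\subset\mathfrak l$. In the latter case $\delta$ denotes a uniformizer. Put $S_R=R\otimes_OS(\mathfrak g)$ and $P_R=JS_R$.

Let $O$ act on $V$ through the modes $z_{(-1)}$, $z\in\mathfrak i$, and put $V_R=R\otimes_OV$. This is a vertex algebra, by the localization used for $\beta\gamma$-systems in [16]. Indeed, for a basis $z^j$ of $\mathfrak i$,
$$[x_{(n)},\varphi(z_{(-1)})]=\hbar\sum_j(\partial_j\varphi)(z_{(-1)})\,[x,z^j]_{(n-1)} .$$
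This formula makes sense for $\varphi\in R$ and extends the action of the modes to $V_R$. The field of $\varphi\in R$ is $\varphi(z(u))$, expanded in a Taylor series around $z_{(-1)}$. The expansion is well defined because only finitely many monomials in the non-negative modes of $\mathfrak i$ act non-trivially on a given vector. These fields and the currents are mutually local, so the reconstruction theorem applies.

We have $V_R/\hbar V_R=P_R$. The subalgebra $JR$ commutes with $\mathfrak n$, and $\{x_\lambda\varphi\}=\{x,\varphi\}$. Since $V$ is a free $O$-module and $O$ is factorial,
$$V=\bigcap_RV_R\subset V_K.\tag{4.1}$$

### 4.2 The classical commutant

Consider the elements of $S_R$ of the form
$$F=s+q_B+\ell+\varphi,\qquad q_B=\tfrac12\sum B^{ij}w_iw_j,\tag{4.2}$$
where $s\in R\otimes\mathfrak l$, $B$ is a symmetric operator on $R\otimes\mathfrak a$, $\ell\in R\otimes\mathfrak a$ and $\varphi\in R$. Let $N_R$ be the $R$-module of those $F$ that commute with $\mathfrak n$. It is a Lie algebra, and it is stable under $\mathfrak g$ because $\mathfrak n$ is an ideal.

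By (3.1), $F$ commutes with $\mathfrak i$ exactly when $s$ lies in
$$\mathfrak s_R=\{s\in R\otimes\mathfrak l:[s,\zeta]=0\}.$$
Moreover $\{F,w\}\in(\rho(s)-BX)w+R$. Hence
$$BX=\rho(s)\qquad\text{for }F\in N_R.\tag{4.3}$$

Put $\mathfrak k_R=\ker X\subset R\otimes\mathfrak a$ and $A_R=\operatorname{Sym}_R\mathfrak k_R$. The elements of $N_R$ with $s=0$ are precisely the elements of $A_R$ of degree at most two. Choose a basis $k_1,\dots,k_p$ of $\mathfrak k_R$. Choose also $F_1,\dots,F_m\in N_R$ giving a basis of the quotient of $N_R$ by these elements. Then
$$\mathfrak t_R=A_RN_R=A_R\oplus A_RF_1\oplus\dots\oplus A_RF_m$$
is a Lie algebra over $A_R$, in which $A_R$ is central.

This Lie algebra is nilpotent. Indeed, $\mathfrak t_R/A_R$ embeds in $A_K\otimes_K\mathfrak s_K$. The centralizer $\mathfrak s_K$ of the generic element $\zeta$ lies in a Cartan subalgebra of $K\otimes\mathfrak l$, and so it is nilpotent.

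Write $P(\mathfrak t_R)=J(A_R[F_1,\dots,F_m])$, with the $F_i$ regarded as independent variables.

**Proposition 4.1.** *For every $R$, the map $P(\mathfrak t_R)\to P_R$ is injective and its image contains $Z(P)$.*

The proof is given in Appendix B.

### 4.3 Quantum lifts

Let $s=\sum s^ja_j\in\mathfrak s_R$, and let $s'\in R\otimes\operatorname{End}\mathfrak l$ be its Jacobian. Differentiating $[\zeta,s]=0$ gives
$$\operatorname{ad}_\zeta\circ\,s'=\operatorname{ad}_s.\tag{4.4}$$
Define a one-form on $\mathfrak l$ by
$$\theta_s(\eta)=\operatorname{tr}(\operatorname{ad}_\eta s')-\operatorname{tr}\operatorname{ad}_{s'\eta}.$$
For $F$ as in (4.2) with $s\in\mathfrak s_R$, put
$$\hat F=\sum:\!s^ja_j\!:-\hbar\,\theta_s(\partial\zeta)+\tfrac12\sum B^{ij}_{(-1)}:\!w_iw_j\!:+\sum:\!\ell^iw_i\!:+\varphi\ \in V_R.\tag{4.5}$$

**Lemma 4.2.** *Let $F,G\in N_R$, $\varphi\in R$, $k,k'\in\mathfrak k_R$ and $x\in\mathfrak g$. Then*

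1. *$\widehat{\varphi F}=\,:\!\varphi\hat F\!:$ and $\widehat{kk'}=\,:\!\hat k\hat k'\!:$;*
2. *$\{x_\lambda\hat F\}=\widehat{\{x,F\}}$;*
3. *$\{\hat F_\lambda\hat G\}=\widehat{\{F,G\}}$.*

*Proof.* For $u=\sum u^ja_j\in R\otimes\mathfrak l$ put
$$\operatorname{div}u=\sum\{a_j,u^j\}=\operatorname{tr}(u'\operatorname{ad}_\zeta).$$
By (4.4), $\operatorname{div}s=\operatorname{tr}\operatorname{ad}_s$ for $s\in\mathfrak s_R$.

(1) Since $JR$ commutes with $\mathfrak n$, the last three terms of (4.5) are $R$-linear. For the first term, write $\eta=\partial\zeta$. Then (2.2) and (4.4) give
$$\sum:\!(\varphi s^j)a_j\!:-\sum\varphi_{(-1)}:\!s^ja_j\!:\,=-\hbar\big(d\varphi(\eta)\operatorname{tr}\operatorname{ad}_s+d\varphi([s,\eta])\big).$$
The Jacobian of $\varphi s$ is $\varphi s'+s\otimes d\varphi$, so the right side equals $\hbar(\theta_{\varphi s}-\varphi\theta_s)(\eta)$. This proves the first identity.

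Next, $\hat k'$ commutes with $\mathfrak a$. Hence (2.2) gives $:\!\hat k\hat k'\!:\,=\sum(k^ik'^j)_{(-1)}:\!w_iw_j\!:$. This differs from $\widehat{kk'}$ by $\frac\hbar2\langle(\partial X)k,k'\rangle$. That expression vanishes, because $(\partial X)k=-X\partial k$ and $Xk'=0$.

(2) The $\mathfrak l$-component of $\{x,s\}$ is $s_x=s'[\zeta,x]+[x,s]$, which lies in $\mathfrak s_R$. By (2.1), the part of $\{x_\lambda\sum:\!s^ja_j\!:\}$ independent of $\lambda$ is the normally ordered form of $\{x,s\}$. The remaining part is
$$\hbar\lambda\big(\kappa(x,s)-\operatorname{div}(s'[\zeta,x])\big).$$
Using (4.4) and $\operatorname{tr}\operatorname{ad}_{[x,s]}=0$, we find
$$
\begin{aligned}
\operatorname{div}(s'[\zeta,x])&=\operatorname{div}s_x-\operatorname{div}[x,s]\\
&=\operatorname{tr}\operatorname{ad}_{s'[\zeta,x]}-\operatorname{tr}(\operatorname{ad}_\zeta\operatorname{ad}_xs')\\
&=-\theta_s([\zeta,x])-\operatorname{tr}(\operatorname{ad}_x\operatorname{ad}_s).
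\end{aligned}
$$
The assignment $s\mapsto\theta_s$ commutes with automorphisms of $\mathfrak l$. Therefore
$$\{x_\lambda\theta_s(\partial\zeta)\}=\theta_{s_x}(\partial\zeta)+\lambda\,\theta_s([\zeta,x]).$$
Combining these formulas with (3.2), we obtain
$$\{x_\lambda\hat s\}=\widehat{\{x,s\}}-\tfrac12\hbar\lambda\operatorname{tr}(\rho(x)\rho(s)).$$

The terms $\ell$ and $\varphi$ produce no integral term in (2.1). The quadratic term produces one, coming from $[[x,w_i],w_j]=\langle X\rho(x)w_i,w_j\rangle$. Thus
$$\{x_\lambda\hat q_B\}=\widehat{\{x,q_B\}}+\tfrac12\hbar\lambda\operatorname{tr}(BX\rho(x)).$$
The two terms linear in $\lambda$ cancel by (4.3).

(3) By (2), $\hat G$ commutes with $\mathfrak n$, and hence with $JR$. So only the first term of (4.5) contributes to $\hat F_{(n)}\hat G$. By (2.2) and (2), this contribution vanishes for $n>0$. For $n=0$ it equals $\hbar\sum s^j_{(-1)}\widehat{\{a_j,G\}}$, which is $\hbar\widehat{\{F,G\}}$ by (1). ∎

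## 5 The centre

### 5.1 Nilpotent families

The commutant found above need not be commutative, so its centre still has to be quantized.

**Families.** A *family* $(A,\mathfrak u)$ consists of a localization $A$ of a complex polynomial ring and a Lie algebra $\mathfrak u$ over $A$ with a basis $1,u_1,\dots,u_r$, where $1$ is central. We identify $A$ with $A1$ and put $P(\mathfrak u)=J(A[u_1,\dots,u_r])$.

**Quantizations.** A *quantization* of the family is a vertex algebra $\mathcal V$ over $\mathbb C[\hbar]$ without $\hbar$-torsion. It is equipped with a central differential subalgebra $JA$ and an $A$-linear map $u\mapsto\hat u$ sending $1$ to the vacuum. We require three properties:

- $[\hat u_\lambda\hat v]=\hbar\widehat{[u,v]}$;
- $JA$ and the $\hat u$ generate $\mathcal V$;
- the induced surjection $P(\mathfrak u)\to\mathcal V/\hbar\mathcal V$ is injective.

**Derivations.** A *classical derivation* of $\mathcal V$ is a sequence of $\mathbb C[\hbar]$-linear operators $\Delta_m$, $m\ge0$, which kill the vacuum and satisfy
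$$[\Delta_m,b_{(n)}]=\sum_j\binom mj(\Delta_jb)_{(m+n-j)},\qquad\Delta_m\hat u=\delta_{m,0}\,\widehat{du}.\tag{5.1}$$
Here $b\in\mathcal V$ and $u\in\mathfrak u$, and $d$ is a derivation of the Lie ring $\mathfrak u$ that restricts to a derivation of $A$ and obeys the Leibniz rule over it. By reduction modulo $\hbar$, the $\Delta_m$ also act on $P(\mathfrak u)$.

**Proposition 5.1.** *Let $\mathcal V$ be a quantization of a nilpotent family $(A,\mathfrak u)$. There is a homomorphism of differential algebras $\psi:Z(P(\mathfrak u))\to Z(\mathcal V)$ with $\psi(f)\equiv f\bmod\hbar$. It commutes with localization of $A$ and with classical derivations. It also commutes with every automorphism of $\mathcal V$ that rescales $\hbar$ and preserves $A$ and $\hat{\mathfrak u}$.*

The proof is given in Appendix A.

### 5.2 Proof of Theorem 3.1

**Quantizing the commutant.** By Lemma 4.2, the lifts of $R$ and $\mathfrak k_R$ commute with all lifts of $N_R$. They define a homomorphism $JA_R\to V_R$ that agrees with (4.5) on $A_R\cap N_R$. Extend the lift $A_R$-linearly to $\mathfrak t_R$, and let $\mathcal V_R\subset V_R$ be the subalgebra generated by its image.

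By Lemma 4.2(3) and Proposition 4.1, $\mathcal V_R$ is a quantization of the nilpotent family $(A_R,\mathfrak t_R)$. Its localization at $R\setminus\{0\}$ is $\mathcal V_K$.

For $x\in\mathfrak g$, the operators $\Delta_m=\hbar^{-1}x_{(m)}$ form a classical derivation of $\mathcal V_R$. On $N_R$ this is Lemma 4.2(2). It extends to $A_RN_R$ by (5.1), because $\{x,A_R\}\subset A_R$ and the non-negative modes of central elements vanish.

**Centrality.** Let $f\in Z(P)$. By Proposition 4.1, $f$ lies in $Z(P(\mathfrak t_K))$. Proposition 5.1 provides $\psi(f)\in\mathcal V_K$. For all $x\in\mathfrak g$ and $m\ge0$,
$$x_{(m)}\psi(f)=\hbar\,\psi(\Delta_mf)=0 .$$

**Absence of poles.** For the local ring $R$ of any divisor, Proposition 4.1 also gives $f\in Z(P(\mathfrak t_R))$. Since $\psi$ commutes with localization, $\psi(f)\in\mathcal V_R\subset V_R$. By (4.1), $\psi(f)$ lies in $V$, and it is central there.

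**Symbols.** The grading of $V$ defines an action of $\mathbb C^\times$ on $V_K$. This action preserves $A_K$ and $N_K$ and commutes with (4.5), so it commutes with $\psi$. If $f$ is homogeneous, then $\psi(f)$ is homogeneous of the same degree and reduces to $f$ modulo $\hbar$.

At $\hbar=1$ we therefore obtain a homomorphism $Z(P)\to\mathfrak z(\hat{\mathfrak g})$ that preserves symbols. In particular, it is injective. It is surjective by (1.1) and induction on the degree. ∎

## 6 Conclusions and discussion

We have shown that the critical centre of a quadratic Lie algebra is isomorphic to its classical limit. In the absence of simple ideals the proof is independent of the Feigin–Frenkel theorem. The critical level enters only through the cancellation in Lemma 4.2(2).

The invariant form plays two roles. It identifies $\mathfrak i$ with $\mathfrak l^*$, which makes the generic stabilizer a centralizer and hence nilpotent. It also identifies the commutator form on $\mathfrak a$ with the operator $X$, which restricts the possible poles to those analysed in Appendix B.

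We make no claim for Lie algebras without such a form. Corollary 3.2 provides commuting lifts of the shifts, but we do not assert that the associated graded algebra is exactly the Mishchenko–Fomenko algebra. It would be interesting to find a closed formula for $\psi$, and to extend the argument to quadratic Lie superalgebras.

## Appendix A Nilpotent families

The induction below adapts the classical reduction of a nilpotent Lie algebra to the centralizer of elements of its second centre [17]. We use the whole second centre, so that no choices are involved.

**Lemma A.1.** *In a quantization $\mathcal V$, the ordered monomials in the modes $\hat u_{i\,(-n)}$, $n\ge1$, applied to the vacuum, form a basis over $JA[\hbar]$. Consequently $\mathcal V=\bigcap_{\mathfrak p}\mathcal V_{\mathfrak p}$, where $\mathfrak p$ runs over the primes of $A$ of height at most one.*

*Proof.* By (2.2), the commutator of two modes acts as a $JA[\hbar]$-linear combination of single modes and the identity. The usual Poincaré–Birkhoff–Witt induction then shows that the monomials span.

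Given a non-trivial linear relation, divide it by the largest possible power of $\hbar$ and reduce modulo $\hbar$. This gives a non-trivial relation in $P(\mathfrak u)$, which is impossible. Thus $\mathcal V$ is free over the factorial ring $A$, and the last assertion follows. ∎

*Proof of Proposition 5.1.* Localizations of quantizations are quantizations. For $b\in A$, formula (5.1) gives $[\Delta_m,b_{(-1)}]=\delta_{m,0}(db)_{(-1)}$. Hence classical derivations extend to localizations.

We use induction on $r$. If $r=0$, then $\mathcal V=JA[\hbar]$ and we take $\psi$ to be the inclusion of $JA$. A classical derivation is then determined by $d|_A$ and acts by the same formulas on both sides.

Let $r>0$, and suppose first that $A$ is a field or a discrete valuation ring. The centre $\mathfrak c$ of $\mathfrak u$ is a direct summand containing $1$. There are two cases.

**Case $\mathfrak c\ne A$.** Take a basis $1,c_1,\dots,c_p$ of $\mathfrak c$, and put $A'=A[c_1,\dots,c_p]$ and $\mathfrak u'=A'\mathfrak u$. Then $(A',\mathfrak u')$ is a nilpotent family of smaller rank with $P(\mathfrak u')=P(\mathfrak u)$. The same algebra $\mathcal V$ quantizes it. We define $\psi$ by induction.

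A derivation $d$ preserves $\mathfrak c$. Thus $[\Delta_m,\hat c_{(-1)}]=\delta_{m,0}(\widehat{dc})_{(-1)}$ for $c\in\mathfrak c$. A classical derivation therefore remains classical for $\mathfrak u'$, and it commutes with $\psi$.

**Case $\mathfrak c=A$.** Let
$$\mathfrak y=\{y\in\mathfrak u:[\mathfrak u,y]\subset A\},$$
and let $\mathfrak u_1$ be the centralizer of $\mathfrak y$. Nilpotency gives $\mathfrak y\ne A$. So $\mathfrak u_1$ is a proper ideal containing $A$, and it is a direct summand.

The pairing $\mathfrak u/\mathfrak u_1\times\mathfrak y\to A$ has no kernel on the left. Lemma 2.1, applied over $\operatorname{Frac}A$, shows that $Z(P(\mathfrak u))\subset Z(P(\mathfrak u_1))$.

The subalgebra $\mathcal V_1\subset\mathcal V$ generated by $JA$ and $\hat{\mathfrak u}_1$ quantizes $\mathfrak u_1$. Define $\psi$ as the restriction of the map for $\mathfrak u_1$.

For $u\in\mathfrak u$, the operators $\hbar^{-1}\hat u_{(m)}$ form a classical derivation of $\mathcal V_1$. They kill every $f\in Z(P(\mathfrak u))$. By induction they kill $\psi(f)$, which is therefore central in $\mathcal V$. Every $d$ preserves $\mathfrak y$ and $\mathfrak u_1$, so $\psi$ commutes with classical derivations of $\mathcal V$.

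**General base.** Both constructions commute with passing from a discrete valuation ring to its fraction field. For general $A$, define $\psi$ over $\operatorname{Frac}A$. If $f\in Z(P(\mathfrak u))$, the cases just treated give $\psi(f)\in\mathcal V_{\mathfrak p}$ for every prime of height one. Lemma A.1 then gives $\psi(f)\in\mathcal V$.

Finally, an automorphism as in the statement multiplies the bracket of $\mathfrak u$ by a constant. It thus preserves $\mathfrak c$, $\mathfrak y$ and $\mathfrak u_1$ at every step, and so commutes with $\psi$. ∎

## Appendix B The commutant along a divisor

Call $s\in\mathfrak s_R$ *tame* if $\rho(s)=BX$ for some symmetric operator $B$ on $R\otimes\mathfrak a$.

By Lemma 3.3, $\mathfrak r=\rho(\mathfrak l)$ is reductive and its centre acts semisimply. The generic element $X$ is regular semisimple in $\mathfrak r$, and its centralizer kills $\ker X$. Hence every $s\in\mathfrak s_K$ is tame: take $B=\rho(s)X^{-1}$ on the image of $X$ and $B=0$ on its kernel.

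Now let $R$ be the local ring of a divisor $D$. A bar denotes reduction modulo $\delta$, and $\Bbbk$ is the residue field.

**Lemma B.1.** *After replacing $R$ by its strict henselization, one of the following holds.*

1. *Every $s\in\mathfrak s_R$ is tame.*
2. *Up to orthogonal conjugation, $X$ and $\rho(\mathfrak s_R)$ lie in $R\otimes\mathfrak h$ for a Cartan subalgebra $\mathfrak h\subset\mathfrak r$. There is a weight $\alpha$ of $\mathfrak a$ such that $\alpha(X)$ is a uniformizer and $\mu(X)$ is a unit for all weights $\mu\notin\mathbb C\alpha$. Moreover $\alpha(\rho(s_1))=1$ for some $s_1\in\mathfrak s_R$.*

*Proof.* The element $\bar X$ is the generic point of a subvariety of $\mathfrak r$ of codimension at most one. It is therefore regular, and the centralizer $\mathfrak r_1$ of its semisimple part has semisimple rank at most one.

The conjugation map from the adjoint group times $\mathfrak r_1$ to $\mathfrak r$ is smooth at $(1,\bar X)$. By Hensel's lemma we may assume that $X\in R\otimes\mathfrak r_1$. Then $\rho(\mathfrak s_R)\subset R\otimes\mathfrak r_1$.

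The adjoint quotient map of $\mathfrak r$ is smooth at regular elements. Near the image of $\bar X$, the adjoint quotient of $\mathfrak r_1$ is étale over that of $\mathfrak r$. So free generators of the invariants of $\mathfrak r_1$, evaluated at $X$, have independent differentials along $D$. At most one of them vanishes on $D$, and it vanishes simply.

Suppose that $\mathfrak r_1$ has semisimple rank one. Write $X=Z+Y$, with $Z$ in the centre of $R\otimes\mathfrak r_1$ and $Y\in\mathfrak{sl}_2(R)$. Here $\bar Y$ is nilpotent and non-zero. Since $\det Y$ vanishes on $D$, the value $\nu(Z)$ is a unit for every non-zero weight $\nu$ of the centre. On these weight spaces $X$ is invertible, and we take $B=\rho(s)X^{-1}$.

We have $\rho(s)=Z'+bY$ with $Z'$ central and $b\in R$. On the zero weight space of the centre this equals $bX$, and we take $B=b$ there. Thus (1) holds.

Suppose that $\mathfrak r_1=\mathfrak h$ is a Cartan subalgebra. The non-zero weights that vanish at $\bar X$, if any, are multiples of a single weight $\alpha$, and $\alpha(X)$ is then a uniformizer. Define $B_s$ to be $\mu(\rho(s))/\mu(X)$ on the weight space of $\mu\neq0$, and zero on the zero weight space. This operator is symmetric. If it is regular for all $s\in\mathfrak s_R$, then (1) holds. Otherwise $\alpha(\rho(\mathfrak s_R))=R$, and (2) holds. ∎

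**Lemma B.2.** *The polynomials $\bar k_1,\dots,\bar k_p,\bar F_1,\dots,\bar F_m$ are algebraically independent over $\Bbbk$.*

*Proof.* The assertion does not depend on the choice of bases. The module $N_R$ is defined by $R$-linear equations, so we may pass to the strict henselization and use Lemma B.1. Note that $\mathfrak s_R$ is a direct summand of $R\otimes\mathfrak l$.

**First case.** Choose a basis $s_j$ of $\mathfrak s_R$ and symmetric operators $B_j$ with $B_jX=\rho(s_j)$. Put $G_j=s_j+q_{B_j}$ and
$$\mathfrak m=R\oplus(R\otimes\mathfrak a)\oplus\bigoplus_jRG_j.\tag{B.1}$$
The $\bar w_i$ and $\bar G_j$ are algebraically independent. By (4.3),
$$N_R=(N_R\cap\mathfrak m)+\operatorname{Sym}^2\mathfrak k_R .$$
The submodule $N_R\cap\mathfrak m$ is the kernel of the bracket map $\mathfrak m\to\operatorname{Hom}(\mathfrak a,R)$, so it is a direct summand of $\mathfrak m$. We can therefore choose the $k_i$ and $F_i$ to be part of a basis of $\mathfrak m$ containing $1$. The assertion follows.

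**Second case.** Take $\delta=\alpha(X)$, and let $\mathfrak s'\subset\mathfrak s_R$ be the kernel of $\alpha\circ\rho$. For $s\in\mathfrak s'$ the operator $B_s$ is regular. Put
$$\mathfrak m'=R\oplus(R\otimes\mathfrak a)\oplus\{s+q_{B_s}:s\in\mathfrak s'\},\qquad N'=N_R\cap\mathfrak m'.$$
As before, $N'$ is a direct summand of $\mathfrak m'$, and $\bar{\mathfrak m}'$ generates a polynomial ring with linear variables $\bar{\mathfrak m}'/\Bbbk$.

The quadratic Casimir element $C$ of $\mathfrak g$ belongs to $N_R$, with $s=\zeta$ and $B=1$. By (4.3), every element of $N_R$ has $\alpha(\rho(s))\in\delta R$. Consequently
$$N_R=RC+N'+\operatorname{Sym}^2\mathfrak k_R .$$
It remains to prove that $\bar C$ is transcendental over $\Bbbk[\bar N']$.

Let $W\neq0$ be the sum of the weight spaces of the non-zero multiples of $\alpha$. Let $\Pi$ be the orthogonal projection onto $W\oplus\mathfrak k_R$. Write $\zeta=\delta s_1+s_2$ with $s_2\in\mathfrak s'$. Then $1-B_{s_2}\equiv\Pi\bmod\delta$, and so
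$$\bar C\in\bar q_\Pi+\bar{\mathfrak m}'.$$

Suppose that $\bar C$ is algebraic over $\Bbbk[\bar N']$. This ring is generated by a subset of the variables, so $\bar C$ belongs to it. The quadratic form $\bar q_\Pi$ is non-degenerate on $\bar W\oplus\bar{\mathfrak k}_R$, which forces $\bar W\subset\bar N'$.

Now consider the $R$-linear operator $\{s_1,\cdot\}$. It preserves $\mathfrak m'$, because $\rho(s_1)$ commutes with every $B_s$ and $\rho([s_1,s])=0$. It preserves $N_R$, and hence $N'$.

On $N'$ this operator is nilpotent. Indeed, it maps $R\oplus\mathfrak k_R$ into $R$, kills $R$, and acts on the quotient $N'/(R\oplus\mathfrak k_R)$ as $\operatorname{ad}_{s_1}$ inside the nilpotent algebra $\mathfrak s_R$. On $\bar W$, modulo constants, it acts as $\rho(s_1)$, whose eigenvalues there are non-zero complex numbers. This is a contradiction. ∎

*Proof of Proposition 4.1.* Over $K$, the $k_i$ and $F_i$ are algebraically independent by construction. By the Jacobian criterion, we can complete them by linear coordinates of $\mathfrak a\oplus\mathfrak l$ to a system with invertible Jacobian matrix over the field of rational functions.

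The $n$-th derivatives of this system are obtained by applying that matrix to the $n$-th derivatives of the linear coordinates. The remaining terms involve only lower derivatives and derivatives of $\zeta$. Hence all jets of the $k_i$ and $F_i$ are algebraically independent over $JK$. This proves injectivity.

By Lemma B.2, the same argument applies modulo $\delta$. So $P(\mathfrak t_R)/\delta\to P_R/\delta$ is injective, and therefore
$$P(\mathfrak t_K)\cap P_R=P(\mathfrak t_R).$$

It now suffices to show that $Z(P)\subset P(\mathfrak t_K)$. Over $K$ every $s$ is tame, so we may use the module $\mathfrak m$ of (B.1). The algebra $S_K$ is generated by $\mathfrak m$ and a complement of $\mathfrak s_K$ in $K\otimes\mathfrak l$. The ideal $\mathfrak i$ commutes with $\mathfrak m$, and its $K$-valued bracket pairing with the complement has no kernel on the complement. Lemma 2.1 gives $Z(P)\subset J(K[\mathfrak m])$.

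Similarly, $\mathfrak a$ commutes with $N_K\cap\mathfrak m$, and its $K$-valued bracket pairing with a complement of this subspace in $\mathfrak m$ has no kernel on the complement. A second application of Lemma 2.1 gives
$$Z(P)\subset J(K[N_K\cap\mathfrak m])=P(\mathfrak t_K).\qquad∎$$
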